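\documentclass[11pt,reqno]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amssymb}
\usepackage{hyperref}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\BB}{\mathbb{B}}
\newcommand{\RP}{\mathbb{RP}^2}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\tor}{\mathfrak{t}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\sx}{\mathsf{x}}
\newcommand{\sy}{\mathsf{y}}
\newcommand{\wt}{\widetilde}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\title{Corks, almost flat connections, and indefinite 4-manifolds}
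\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
For every $n$, we construct a cork whose boundary involution does not extend as a diffeomorphism over any $4$-manifold $X$ with $\min\{b^+(X),b^-(X)\}<n$ and no $2$-torsion in $H_1(X;\Z)$. The case $n=1$ answers a question of Alfieri, Dai, Mallick and Taniguchi on definite bounding. As an application, we obtain homeomorphic contractible $4$-manifolds which remain nondiffeomorphic after any prescribed number of stabilizations by $S^2\times S^2$. The proof uses anti-self-dual connections of small energy whose boundary values lie near a finite-dimensional family of almost flat connections.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:1}

Suppose that an integer homology sphere $Y$ carries an orientation-preserving involution $\tau$ and bounds a smooth contractible $4$-manifold $W$. Freedman's theorem \cite{Fre} extends $\tau$ to a homeomorphism of $W$. When there is no smooth extension, $(W,\tau)$ is called a \textit{cork}; the first example is due to Akbulut \cite{Ak}. Every cork involution does extend smoothly over some $4$-manifold, namely $W\# m(S^2\times S^2)$ for $m$ large \cite{Wa,Go}. One may therefore ask how large a manifold admitting an extension has to be.

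Lin-Ruberman-Saveliev \cite{LRS} found the first \textit{strong} cork, for which no homology ball admits an extension, and Dai-Hedden-Mallick \cite{DHM} found many others. Kang \cite{Ka} constructed a cork for which $m=1$ does not suffice. Alfieri-Dai-Mallick-Taniguchi \cite{ADMT} brought the Chern-Simons filtration to bear on the problem, and asked whether a cork involution can fail to extend over all definite manifolds, of both signs. Their methods have since detected further strong corks \cite{Mu,DMT}.

In this paper we answer that question, and show more generally that both $b^+$ and $b^-$ can be forced to be arbitrarily large.

\subsection{Statement of results}\label{sec:1.1}

An \textit{equivariant filling} of $(Y,\tau)$ is a compact, connected, oriented, smooth $4$-manifold $X$ with $\partial X=Y$ over which $\tau$ extends as a diffeomorphism. The extension need not be an involution, and its action on homology is unrestricted. We write
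\[
\tor(X)=\dim H_1(X;\Z_2)-b_1(X),
\]
which vanishes exactly when $H_1(X;\Z)$ has no $2$-torsion. Our main technical result is the following; see Section~\ref{sec:2.1} for conventions.

\begin{thm}\label{thm:family}
For each even $N\geq2$ there is a sequence of equivariant homology spheres $Y_{N,k}$, each bounding a contractible manifold, with the following property. Let $Z$ be any equivariant homology sphere. If $k$ is sufficiently large, depending on $N$ and $Z$, then every equivariant filling $X$ of $Y_{N,k}\# Z$ satisfies
\[
b^+(X)+\tor(X)\geq N-1.
\]
\end{thm}

The manifold $Y_{N,k}$ is $(+1)$-surgery on a slice boundary link with $2N^2$ components.

\subsubsection{Equivariant bounding}
In \cite[Theorem 1.2]{ADMT}, a cork is constructed with the following property. Among fillings with $H_1(X;\Z_2)=0$, its involution extends over no negative-definite one, and it has no extension acting as $\pm\mathrm{id}$ on $H_2(X;\mathbb Q)$ over a positive-definite one. We remove both the restriction on the action and the assumption of definiteness.

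\begin{thm}\label{thm:main}
For every $n\geq1$ there is a cork $(W,\tau)$ such that every equivariant filling $X$ of $(\partial W,\tau)$ satisfies
\[
b^+(X)+\tor(X)\geq n\qquad\text{and}\qquad b^-(X)+\tor(X)\geq n.
\]
In particular, $\tau$ does not extend over any definite manifold, of either sign, whose first homology has no $2$-torsion.
\end{thm}

The last sentence answers the question of \cite[Section 1.1.1]{ADMT}, where definite boundings are understood to have $H_1(X;\Z_2)=0$. Under that same hypothesis, \cite[Corollary 1.3]{ADMT} excludes fillings with $b_2\leq1$. We obtain an arbitrary bound with no hypothesis on $H_1$.

\begin{cor}\label{cor:b2}
For every $n$ there is a cork whose boundary involution does not extend over any compact oriented $4$-manifold $X$ with $\dim H_2(X;\Z_2)<2n$.
\end{cor}

\subsubsection{Stabilizations of contractible manifolds}
The involution in Theorem~\ref{thm:main} does not extend over $W'\# m(S^2\times S^2)$ for any $m<n$ and any homology ball $W'$ with boundary $\partial W$. As in \cite{Ka}, the construction of Akbulut-Ruberman \cite{AR} converts this into a statement with no marking of the boundary.

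\begin{thm}\label{thm:absolute}
For every $n$ there are homeomorphic compact contractible $4$-manifolds $V_1$ and $V_2$ such that $V_1\# M$ and $V_2\# M$ are not diffeomorphic for any closed, simply-connected $4$-manifold $M$ with $\min\{b^+(M),b^-(M)\}<n$.
\end{thm}

Thus the number of stabilizations in Wall's theorem is unbounded for contractible manifolds. The best previous lower bound that we know of is Kang's, that one stabilization is not enough. For related problems, Guth \cite{Gu} proved that the number of internal stabilizations needed for exotic disks is unbounded, and Kang-Park-Taniguchi \cite{KPT} found an exotic diffeomorphism surviving two stabilizations.

\begin{rem}
We do not know whether the term $\tor(X)$ can be dropped from Theorem~\ref{thm:main}. It arises in separating the trivial connection on $X$ from the other central flat connections. Our method also says nothing about Wall's problem for closed manifolds, where there are no instantons of small positive energy.
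\end{rem}

\subsubsection{Comparison to other invariants}
The involutive $r_s$-invariant of \cite{ADMT} is monotone under negative-definite cobordisms. To treat indefinite manifolds, we use the principle that each positive direction of the intersection form costs one factor of the class $w_3\in H^3(BSO(3);\Z_2)$. This principle is not ours. It underlies Fr\o yshov's invariant $q_3$ \cite{Fro} and the inequality $-b^+\leq q_3(Y')-q_3(Y)\leq b^-$ which Daemi-Liu-Miller Eismeier \cite{DLM} prove for cobordisms without $2$-torsion in $H_1$. However, $q_3$ vanishes on the boundary of any cork. Our task is to bring in the involution, and above all to find corks for which the resulting obstruction is large and can be computed. Our way of obtaining both signs at once, by summing manifolds with very different energy scales, is modeled on Nozaki-Sato-Taniguchi \cite{NST}.

\subsubsection{Instanton-theoretic aspects of the construction}
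We do not use Floer homology. For a suitable metric on $Y_{N,k}$, the operator $*d$ has $2N$ small eigenvalues on coclosed forms, half of each sign. They correspond to a family of almost flat $SU(2)$-connections parameterized by small $(x,y)\in\mathfrak{su}(2)^N\oplus\mathfrak{su}(2)^N$, on which the Chern-Simons functional is approximately
\[
2\sum_{i,j}|[x_i,y_j]|^2.
\]
The boundary value of an anti-self-dual (ASD) connection has nonpositive Chern-Simons functional. A filling therefore gives a cycle near the zero set of this quartic. Away from the commuting tuples, the zero set consists of two sheets $\{x=0\}$ and $\{y=0\}$, which $\tau$ exchanges. For an equivariant filling the two sheets contribute equally, and so cancel modulo two. This forces $b^+$ to be large.

The use of small energy to gain compactness goes back to Fintushel-Stern and Furuta \cite{FS,Fu}. Our boundary value problem is in the spirit of the relative Bauer-Furuta invariant \cite{Ma,Kh} and of Lipyanskiy's semi-infinite cycles \cite{Li}.

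\medskip\noindent
\textbf{Organization.} Section~\ref{sec:2} fixes conventions and records the linear theory. Section~\ref{sec:3} contains the finite-dimensional obstruction, and Section~\ref{sec:4} the gauge theory. In Section~\ref{sec:5} we construct the examples and prove the results stated above.

\section{Background and definitions}\label{sec:2}

\subsection{Equivariant homology spheres}\label{sec:2.1}

\begin{defn}
An \textit{equivariant homology sphere} is an oriented integer homology $3$-sphere with a smooth orientation-preserving involution whose fixed set is a circle.
\end{defn}

We denote all such involutions by $\tau$, and form connected sums at fixed points. Boundaries are oriented with the outward normal first. If $X$ is an equivariant filling, we isotope the extension $\wt\tau$ so that it equals $\mathrm{id}\times\tau$ on a collar. Equivariant fillings and cobordisms can then be glued.

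\subsection{The Chern-Simons functional}
Identify $\g=\mathfrak{su}(2)$ with $\R^3$, with its cross product and inner product. All bundles are trivialized, so a connection is a $\g$-valued $1$-form $a$, with curvature $F_a=da+\frac12[a\wedge a]$. Put
\[
\Omega(a)=\la a\wedge da\ra+\tfrac13\la a\wedge[a\wedge a]\ra,\qquad cs(a)=\int_Y\Omega(a).
\]
Expanding gives
\begin{equation}\label{eq:expand}
\Omega(a+b)=\Omega(a)+2\la F_a\wedge b\ra+\la b\wedge d_ab\ra+\tfrac13\la b\wedge[b\wedge b]\ra-d\la a\wedge b\ra.
\end{equation}
Since $d\Omega(A)=\la F_A\wedge F_A\ra$, an ASD connection $A$ on a $4$-manifold $X$ with boundary $Y$ satisfies
\begin{equation}\label{eq:energy}
\|F_A\|_{L^2}^2=-cs(A|_Y).
\end{equation}

\subsection{A linear boundary value problem}\label{sec:2.3}
Let $Y$ be a Riemannian homology sphere. The operator $D=*d$ on real coclosed $1$-forms is self-adjoint, with discrete spectrum and no kernel. Given $\lambda>0$, we denote by:
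\begin{itemize}
\item $\cK$ the closed span of the eigenforms with eigenvalue at least $\lambda$;
\item $\Pi$ the $L^2$-orthogonal projection of the space of all $1$-forms onto $\cK^\perp$; and
\item $\nu$ the number of eigenvalues in $(0,\lambda)$, counted with multiplicity.
\end{itemize}
For $b\in\cK$ we write $|b|_s=\|D^sb\|_{L^2}$. We use the same notation for $\g$-valued forms.

\begin{lem}\label{lem:linear}
Let $X$ be a compact, connected, oriented Riemannian $4$-manifold, cylindrical near $\partial X=Y$. For each integer $l\geq4$, the operator on real $1$-forms
\[
La=(d^*a,\ d^+a,\ \Pi(a|_Y)),\qquad L\colon L^2_{l+1}\to L^2_l\oplus L^2_l\oplus\Pi L^2_{l+1/2},
\]
is Fredholm of index $b_1(X)-b^+(X)-\nu$.
\end{lem}

\begin{proof}
Let $\Omega^1_{CC}$ be the space of coclosed forms on $X$ with coclosed restriction to $Y$. Khandhawit \cite[Propositions 1 and 2]{Kh} shows that $\Omega^1(X)=\Omega^1_{CC}\oplus d\Omega^0(X)$. He also shows that on $\Omega^1_{CC}$, the operator $d^+$ together with the boundary projection to the nonpositive eigenspaces of $D$ is Fredholm of index $b_1(X)-b^+(X)-b_1(Y)$. Adding $\nu$ eigenforms to the target lowers the index by $\nu$. The operator $L$ is the direct sum of the result with $d\phi\mapsto(\Delta\phi,d\phi|_Y)$, which is an isomorphism by the solution of the Dirichlet problem.
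\end{proof}

In particular, $\|a\|_{L^2_{l+1}}\leq C(\|La\|+\|a\|_{L^2})$. Since the index does not depend on $l$, neither do the kernel and cokernel. This gives the usual regularity statement: if $a\in L^2_5$ and $La$ lies in the target space for $l$, then $a\in L^2_{l+1}$.

\section{Algebraic preliminaries}\label{sec:3}

\subsection{Equivariant cohomology}
Let $G\cong\Z_2\times\Z_2$ be the group of diagonal matrices in $SO(3)$. It acts by automorphisms on $\g$ and on $SU(2)$. We write $H^*_G$ for Borel cohomology with $\Z_2$-coefficients. Then
\[
\Lambda=H_G^*(\mathrm{pt})=\Z_2[s_1,s_2,s_3]/(s_1+s_2+s_3),
\]
where $s_i$ is the Euler class of the $i$th coordinate axis of $\g$. The Euler class of $\g$ is
\[
w=s_1s_2s_3.
\]
We use the localization theorem \cite{AP} in two forms. First, for a compact $G$-manifold, restriction to the fixed set is an isomorphism after inverting $w$. Second, if $c$ is a compactly supported class on a $G$-manifold $\cN$ with isolated fixed points, then
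\begin{equation}\label{eq:loc}
\int_{\cN}c=\sum_{p\in\cN^G}\frac{c|_p}{e(T_p\cN)}\quad\text{in }\Lambda[w^{-1}].
\end{equation}

\begin{lem}\label{lem:su2}
There is a class $\varrho\in H^3_G(SU(2))$ which restricts to $0$ at $1$ and to $w$ at $-1$. It satisfies $\varrho(\varrho+w)=0$, and its pullback under multiplication is $\varrho\otimes1+1\otimes\varrho$.
\end{lem}

\begin{proof}
Let $\varrho$ be dual to the point $-1$. Since $SU(2)$ is the one-point compactification of $\g$, the equivariant cohomologies of $SU(2)$ and $SU(2)^2$ are free over $\Lambda$. Both identities may thus be checked at the fixed points, where they are clear.
\end{proof}

\subsection{Noncommuting tuples}
Let $S$ be the unit sphere in $\g^m$, where $m\geq2$. Let $S^{\mathrm{ab}}\subset S$ be the closed submanifold of tuples which span a line, and put $S^*=S-S^{\mathrm{ab}}$.

\begin{lem}\label{lem:height}
The class $w^{m-2}$ is nonzero in $H^*_G(S^*)$.
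\end{lem}

\begin{proof}
By the Gysin sequence, $H_G^*(S)=\Lambda/(w^m)$. The kernel of restriction to $S^*$ is the image of the pushforward from $S^{\mathrm{ab}}$.

Let $\gamma\subset\g$ be the tautological line bundle over $\RP$, with Euler class $h$. Then $S^{\mathrm{ab}}$ is the sphere bundle of $\gamma^{\oplus m}$. The ring $H_G^*(\RP)=\Lambda[h]/\prod_i(h+s_i)$ is free over $\Lambda$, and in it $h$ divides $w$. Hence $h$ is not a zero divisor, and the Gysin sequence shows that every class on $S^{\mathrm{ab}}$ comes from some $\phi\in H_G^*(\RP)$.

Now $S^{\mathrm{ab}}$ is the transverse zero set of the evident section of $(\gamma^\perp)^{\oplus m}$ over $S\times\RP$. At the $i$th fixed point of $\RP$, both $\gamma^\perp$ and the tangent space have Euler class $w/s_i$. By \eqref{eq:loc}, the pushforward of $\phi$ to $S$ is therefore represented by
\[
\int_{\RP}\phi\, e(\gamma^\perp)^m=\sum_i\phi_i\,(w/s_i)^{m-1},
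\]
where $\phi_i\in\Lambda$ is the restriction of $\phi$ to that point.

So if $w^{m-2}$ vanished on $S^*$, we could write $w^{m-2}=\sum_i f_i\,(w/s_i)^{m-1}$ in $\Lambda$. By unique factorization, $s_i^{m-2}$ would divide $f_i$. Dividing by $w^{m-2}$ would then put $1$ in the ideal generated by the $w/s_i$, which is absurd.
\end{proof}

Now let $N\geq 2$ be even and $m=2N$. Write points of $\g^{2N}$ as $u=(x_1,\dots,x_N,y_1,\dots,y_N)$. Put $i^*=N+1-i$, and let $\tau$ act by exchanging $x_i$ with $y_{i^*}$ for every $i$. Define
\[
Q(u)=\sum_{i,j}|[x_i,y_j]|^2.
\]

\begin{prop}\label{prop:model}
Let $\BB$ be the closed unit ball in $\g^{2N}$. There is a compact set $P\subset S$, invariant under $G$ and $\tau$, such that:
\begin{enumerate}
\item $Q>0$ on $P$; and
\item if $\xi\in H^*_G(\BB,P)$ is fixed by $\tau^*$ and has image $w^j$ in $H^*_G(\BB)=\Lambda$, then $j\geq2N-1$.
\end{enumerate}
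\end{prop}

\begin{proof}
Let $S'\subset S$ be the complement of a small open metric neighborhood of $S^{\mathrm{ab}}$. It is invariant under $SO(3)\times O(2N)$ and is an equivariant deformation retract of $S^*$. Put
\[
S'_x=S'\cap\{|y|\leq2|x|\},\qquad S'_y=S'\cap\{|x|\leq2|y|\},\qquad P=S'_x\cap S'_y.
\]
At a point of $P$, some $x_i$ and some $y_j$ are nonzero. If $Q$ vanished there, all the coordinates would be parallel, which is impossible in $S'$. This proves (1).

The interiors of $S'_x$ and $S'_y$ cover $S'$, so the Mayer-Vietoris sequence gives
\[
H^*_G(S',P)\cong H^*_G(S',S'_x)\oplus H^*_G(S',S'_y).
\]
The involution exchanges the summands. Hence the restriction of $\xi$ to $(S',P)$ has the form $\xi_1+\tau^*\xi_1$. On the other hand, $\tau$ is a product of $N$ transpositions and so lies in the connected group $SO(2N)$. It therefore acts trivially on $H_G^*(S')$. It follows that $w^j=0$ in $H_G^*(S')$, and (2) follows from Lemma~\ref{lem:height}.
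\end{proof}

\section{The analytic construction}\label{sec:4}

In this section we show that an equivariant filling produces a class $\xi$ as in Proposition~\ref{prop:model}.

\subsection{The moduli space}
We use the notation of Section~\ref{sec:2.3}. The geometry of $Y$ enters through a constant $\kappa\geq1$ such that all smooth $b\in\cK\otimes\g$ satisfy
\begin{equation}\label{eq:sobolev}
\|b\|_{L^2}+\|b\|_{L^3}\leq\kappa|b|_{1/2},\qquad
\|b\|_{L^6}+\|\nabla b\|_{L^2}\leq\kappa|b|_1,\qquad
\|\nabla b\|_{L^3}\leq\kappa|b|_{3/2}.
\end{equation}

\begin{thm}\label{thm:class}
For each $\kappa\geq1$ there is $\delta\in(0,1)$ with the following property. Let $(Y,\tau)$ be an equivariant homology sphere with an invariant metric, and let $\lambda>0$ be such that \eqref{eq:sobolev} holds. Let $\BB\subset\g^m$ be a closed ball about the origin, on which $\tau$ acts by an involution in $O(m)$. Let $\sigma\colon\BB\to\Omega^1(Y;\g)$ be a smooth $G$-equivariant map with $\sigma(\tau u)=\tau^*\sigma(u)$. Put
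\[
f(u)=cs(\sigma(u))-4\kappa^2\|F_{\sigma(u)}\|_{L^2}^2,
\]
and suppose that
\begin{equation}\label{eq:small}
\|\sigma(u)\|_{L^3}\leq\delta\quad\text{and}\quad f(u)\geq-\delta^2/8\qquad\text{for all }u\in\BB.
\end{equation}
Let $P\subset\BB$ be a compact set, invariant under $G$ and $\tau$, on which $f>0$. Then for every equivariant filling $X$ of $(Y,\tau)$, there is a $\tau^*$-invariant class $\xi\in H_G^*(\BB,P)$ whose image in $\Lambda$ is
\[
w^{\,\nu+b^+(X)+\tor(X)}.
\]
\end{thm}

It is essential that $\delta$ depends only on $\kappa$. In this section, $C$ denotes a constant depending only on $\kappa$. Constants denoted $C'$ may depend on all of the data, including $X$ and $\delta$, but not on the point of the moduli space.

Give $X$ a metric which is cylindrical near $Y$. Let $\cG$ be the group of $L^2_6$ maps $X\to SU(2)$ equal to $1$ on $Y$. It acts freely on the space of $L^2_5$ connections and preserves their restrictions to $Y$. The quotient $\cB$ is a Hilbert manifold with a smooth $G$-action. As in \cite[Section 4.2]{DK}, charts are given by the slices $d_A^*a=0$, since $d_A^*d_A$ is invertible with Dirichlet boundary conditions.

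\begin{defn}
Let $\cM$ be the set of pairs $([A],u)\in\cB\times\BB$ such that
\[
F_A^+=0,\qquad b:=A|_Y-\sigma(u)\in\cK\otimes\g,\qquad |b|_{1/2}<\delta.
\]
\end{defn}

Let $\mathcal U\subset\cB\times\BB$ be the open set where $|(1-\Pi)b|_{1/2}<\delta$. Then $\cM$ is the zero set of the $G$-equivariant section $\Phi=(F_A^+,\Pi b)$ of a Hilbert bundle $\mathcal E\to\mathcal U$. For fixed $u$, the linearization of $\Phi$ together with the slice condition is a compact perturbation of $L\otimes\g$.

\subsection{Compactness}

\begin{lem}\label{lem:energy}
If $\delta$ is small enough in terms of $\kappa$, then every point of $\cM$ satisfies
\[
\|F_A\|_{L^2}^2+\tfrac12|b|_{1/2}^2\leq-f(u).
\]
In particular, $\|F_A\|_{L^2}\leq\delta$, $|b|_{1/2}\leq\delta/2$, and $u\notin P$.
\end{lem}

\begin{proof}
Write $\sigma=\sigma(u)$. By \eqref{eq:expand}, \eqref{eq:sobolev} and H\"older's inequality,
\[
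cs(\sigma+b)\geq cs(\sigma)-2\kappa\|F_\sigma\|_{L^2}|b|_{1/2}+|b|_{1/2}^2-C\delta|b|_{1/2}^2.
\]
If $C\delta\leq1/4$, the right side is at least $f(u)+\frac12|b|_{1/2}^2$. Now apply \eqref{eq:energy} and \eqref{eq:small}.
\end{proof}

\begin{lem}\label{lem:slice}
Let $A_\infty$ be an $L^8$ connection on $X$. There is a smooth connection $A_0$ such that every $L^2_5$ connection sufficiently $L^8$-close to $A_\infty$ is $\cG$-equivalent to some $A_0+a$ with $d_{A_0}^*a=0$ and $\|a\|_{L^8}\leq1$. If the connection represents a point of $\cM$, then $a$ is smooth.
\end{lem}

\begin{proof}
Consider the smooth map $(A_0,A,\zeta)\mapsto d_{A_0}^*((e^\zeta)^*A-A_0)\in L^8_{-1}$, where $A_0,A\in L^8$ and $\zeta\in L^8_1$ vanishes on $Y$. Its $\zeta$-derivative at $(A_\infty,A_\infty,0)$ is $d_{A_\infty}^*d_{A_\infty}$. This is an injective compact perturbation of the Dirichlet Laplacian, and so is invertible. By the implicit function theorem, the map has a small zero $\zeta$ whenever $A_0$ and $A$ are near $A_\infty$. Fix a smooth such $A_0$.

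Put $h=e^\zeta$ and $A'=h^*A$. Applying $d^*$ to $dh=hA'-Ah$ shows that $\Delta h\in L^4$. Thus $h\in L^4_2$, and iterating regularity for the Dirichlet problem gives $h\in\cG$. At a point of $\cM$, the form $a=A'-A_0$ satisfies
\begin{equation}\label{eq:slice}
d_{A_0}^*a=0,\qquad d_{A_0}^+a=-F_{A_0}^+-\tfrac12[a\wedge a]^+,\qquad \Pi(a|_Y)=\Pi(\sigma(u)-A_0|_Y).
\end{equation}
Since $L^2_l$ is an algebra for $l\geq5$, regularity for $L$ shows that $a$ is smooth.
\end{proof}

The next lemma rules out concentration of curvature, both in the interior and at the boundary.

\begin{lem}\label{lem:bochner}
If $\delta$ is small enough in terms of $\kappa$, then $\|F_A\|_{L^4}$ and $|b|_{3/2}$ are bounded on $\cM$.
\end{lem}

\begin{proof}
By Lemma~\ref{lem:slice} we may take $A$ smooth. In temporal gauge on the collar, $A$ is a path $a(t)$ with $\dot a=-B$, where $B=*F_a$ and $t$ increases outward. Thus $|F_A|^2=2|B|^2$ and $\dot B=-*d_aB$. Since $F_A$ is harmonic, integrating the Weitzenb\"ock formula gives
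\begin{equation}\label{eq:bochner}
\|\nabla_AF_A\|_{L^2}^2+2\int_Y\la B\wedge d_aB\ra\leq C'\|F_A\|_{L^2}^2+c_1\|F_A\|_{L^2}\|F_A\|_{L^4}^2,
\end{equation}
where $c_1$ is an absolute constant and now $a=\sigma+b$.

We first bound the boundary term from below. Put $s=|b|_{3/2}$, so that $|b|_1^2\leq|b|_{1/2}|b|_{3/2}\leq\delta s$. Write $B=Db+B'$, where
\[
B'=*\big(F_\sigma+[\sigma\wedge b]+\tfrac12[b\wedge b]\big).
\]
By \eqref{eq:sobolev}, we have $\|Db\|_{L^3}\leq Cs$ and $\|a\|_{L^3}\leq C\delta$. Moreover,
\begin{align*}
\|B'\|_{L^3}&\leq C'+C\|b\|_{L^6}^2\leq C'+C\delta s,\\
\|dB'\|_{L^{3/2}}&\leq C'(1+|b|_1)+C\|b\|_{L^3}\|\nabla b\|_{L^3}\leq C'+C\delta s.
\end{align*}
Expanding and using H\"older's inequality, we find
\begin{align*}
\int_Y\la B\wedge d_aB\ra
&=s^2+\int_Y\la(2Db+B')\wedge dB'\ra+\int_Y\la B\wedge[a\wedge B]\ra\\
&\geq s^2-C\delta s^2-C'(1+s).
\end{align*}
For $C\delta\leq1/4$, this is at least $\frac12s^2-C'$.

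Next, there is an \textit{absolute} constant $c_0$ such that functions on $X$ satisfy
\[
\|\phi\|_{L^4}^2\leq c_0\|d\phi\|_{L^2}^2+C'\|\phi\|_{L^2}^2.
\]
To see this, choose functions $\chi_i$ with $\sum\chi_i^2=1$, supported in charts which are $2$-bi-Lipschitz to Euclidean balls or half-balls, and sum the Euclidean inequalities for the $\chi_i\phi$. Apply this to $\phi=|F_A|$ and use Kato's inequality. If $c_0c_1\delta\leq1/2$, then \eqref{eq:bochner} becomes $\frac12\|\nabla_AF_A\|_{L^2}^2+s^2\leq C'$. The lemma follows.
\end{proof}

We now fix $\delta$ so that Lemmas~\ref{lem:energy} and \ref{lem:bochner} hold.

\begin{prop}\label{prop:compact}
The space $\cM$ is compact. The same holds for the union of the moduli spaces over a smooth path of metrics on $X$ which agree near $Y$.
\end{prop}

\begin{proof}
Take a sequence $([A_n],u_n)$ in $\cM$ with $A_n$ smooth. We pass to subsequences freely. Uhlenbeck's theorem \cite[Theorem A]{We} says that on a compact $4$-manifold, possibly with boundary, a sequence of connections with $L^4$-bounded curvature has a subsequence which is bounded in $L^4_1$ after gauge transformations. Let $h_n$ be these gauge transformations; by approximation they may be taken smooth. Then $h_n^*A_n$ converges in $L^8(X)$, and its restriction converges in $L^8(Y)$.

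The $h_n$ need not lie in $\cG$, and we correct this as follows. By Lemma~\ref{lem:bochner}, $A_n|_Y$ is bounded in $L^2_{3/2}$, so it converges in $L^8(Y)$. The identity $dh_n=h_n(h_n^*A_n)-A_nh_n$ shows first that $h_n|_Y$ is bounded in $L^8_1(Y)$, so that it converges uniformly, and then that it converges in $L^8_1(Y)$. For a fixed large $n_0$ and $n\geq n_0$, we can thus write $h_n|_Y=e^{\zeta_n}h_{n_0}|_Y$ with $\zeta_n$ smooth and convergent in $L^8_1(Y)$. Extend $\zeta_n$ over $X$ using a fixed cutoff function on the collar. Then $h_nh_{n_0}^{-1}e^{-\zeta_n}$ lies in $\cG$ and takes $A_n$ to a sequence converging in $L^8(X)$.

By Lemma~\ref{lem:slice}, we may now assume that $A_n=A_0+a_n$, where $a_n$ is a smooth solution of \eqref{eq:slice} with $\|a_n\|_{L^8}\leq1$. The Gagliardo-Nirenberg inequalities give
\[
\|[a_n\wedge a_n]\|_{L^2_5}\leq C'\|a_n\|_{L^8}\|a_n\|_{L^{8/3}_5}.
\]
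The estimate for $L$ then yields $\|a_n\|_{L^2_6}\leq C'(1+\|a_n\|_{L^{8/3}_5})$. Since $L^2_6\subset L^{8/3}_5$ is compact and $a_n$ is bounded in $L^2$, the last term can be absorbed. So $a_n$ is bounded in $L^2_6$ and converges in $L^2_5$. The limit has $|b|_{1/2}\leq\delta/2$ and therefore lies in $\cM$. All of the estimates are uniform over a compact path of metrics.
\end{proof}

\subsection{Construction of $\xi$}

We first identify the $G$-fixed points of $\cM$. Fix a basepoint $y_0\in Y$ with $\tau(y_0)=y_0$. Holonomy around a loop $\gamma$ in $X$ based at $y_0$ is a $G$-equivariant map $\mathrm{hol}_\gamma\colon\cB\to SU(2)$.

A fixed point of $\cM$ has $u=0$, and $\sigma(0)=0$ by equivariance. By Lemma~\ref{lem:energy}, $A$ is flat and $A|_Y=0$. Such a point of $\cB$ is determined by its holonomy, which must take values in $SU(2)^G=\{\pm1\}$. Thus there are finitely many fixed points, and the trivial connection is one of them. At each of them, the adjoint bundle has a parallel trivialization extending the given one on $Y$. The linearized operator is therefore $G$-equivariantly isomorphic to $L\otimes\g$.

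\begin{proof}[Proof of Theorem~\ref{thm:class}]
We use the standard finite-dimensional reduction of a Fredholm section. At a fixed point of $\cM$, the cokernel of the linearization of $\Phi$ in the $\cB$-directions is a sum of copies of $\g$. At any other point the stabilizer is a proper subgroup of $G$, all of whose irreducible representations occur in $\g$. By compactness, using cutoff functions and averaging, we can thus find $r$ and an equivariant bundle map $\psi\colon\mathcal U\times\g^r\to\mathcal E$ which surjects onto these cokernels along $\cM$.

Let $\cN$ be a small invariant neighborhood of $\cM\times\{0\}$ in
\[
\{(p,v)\in\mathcal U\times\g^r:\Phi(p)+\psi_p(v)=0\}.
\]
It is a finite-dimensional $G$-manifold, and the projection $\pi\colon\cN\to\BB$ is a submersion. The map $v\colon\cN\to\g^r$ has zero set $\cM$, so it pulls the Thom class back to a class $\Theta\in H^{3r}_G(\cN,\cN-\cM)$. As $\cM$ is compact and $\pi(\cM)$ misses $P$, integration along the fibers defines
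\[
\xi(z)=\pi_!(z\,\Theta)\in H_G^*(\BB,P)\qquad\text{for }z\in H^*_G(\cB).
\]

This class does not depend on $\psi$. Indeed, any two choices are contained in their direct sum, and the smaller manifold $\cN$ is cut out of the larger one transversely by the additional coordinates of $v$. It does not depend on the metric on $X$ either. For a path of metrics, Proposition~\ref{prop:compact} allows us to make the same construction over $\BB\times[0,1]$, and $\pi_!$ commutes with restriction to the two ends.

Since $\tau$ is an orientation-preserving isometry of $Y$, it preserves $\cK$. The map $([A],u)\mapsto([\wt\tau^*A],\tau u)$ therefore identifies the problem for a given metric with the problem for its pullback under $\wt\tau$. It follows that $\xi(z)$ is $\tau^*$-invariant whenever $z$ is invariant under the action of $\wt\tau$ on $\cB$.

We now choose $z$. Put $\varrho_\gamma=\mathrm{hol}_\gamma^*\varrho$. By Lemma~\ref{lem:su2}, the map $\gamma\mapsto\varrho_\gamma$ is a homomorphism on $\pi_1(X,y_0)$, and so factors through $H_1(X;\Z_2)$. For a basis $\gamma_1,\dots,\gamma_d$ of $H_1(X;\Z_2)$, let
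\[
z=\prod_{i=1}^d(w+\varrho_{\gamma_i}).
\]
Because $(w+\varrho_{\gamma_i})\varrho_{\gamma_i}=0$, this is unchanged when $\gamma_j$ is replaced by $\gamma_j+\gamma_i$ with $i\neq j$. So $z$ is independent of the basis, and hence invariant under $\wt\tau$. Set $\xi=\xi(z)$.

The image of $\xi$ in $\Lambda$ is the integral of $z\,\Theta$ over $\cN_0=\pi^{-1}(0)$. As $G$ fixes no nonzero vector of $\g^r$, the fixed points of $\cN_0$ are those of $\cM$. The class $z$ restricts to $w^d$ at the trivial connection and to zero at the other fixed points. At the trivial connection, $\Theta$ restricts to $w^r$. By Lemma~\ref{lem:linear}, the tangent space to $\cN_0$ there is a sum of $r+b_1(X)-b^+(X)-\nu$ copies of $\g$. Hence \eqref{eq:loc} gives
\[
\int_{\cN_0}z\,\Theta=w^{\,d-b_1(X)+b^+(X)+\nu},
\]
and $d-b_1(X)=\tor(X)$.
\end{proof}

\section{Examples and applications}\label{sec:5}

\subsection{The manifolds $Y_{N,k}$}\label{sec:5.1}

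We begin with a sequence of framed knots. Let $R$ be the exterior of the $(2,1)$-cable pattern in a solid torus. Let $\mu,\ell$ be the meridian and longitude of the solid torus, and let $\mu'$ be the meridian of the pattern. Then $\mu=2\mu'$ in $H_1(R)$, and we frame the pattern by the longitude $\ell'$ with $\ell'=2\ell$ in $H_1(R)$.

Let $J_0$ be the unknot with framing $+1$, and let $J_j$ be the framed satellite of the framed knot $J_{j-1}$ with this pattern. Denote the meridian and framing curve of $J_j$ by $\mu_j$ and $\ell_j$. The exterior of $J_k$ is
\[
M_k=R_0\cup R_1\cup\dots\cup R_k,
\]
where $R_0$ is a solid torus and the other $R_j$ are copies of $R$. We have
\begin{equation}\label{eq:cable}
\ell_0=\mu_0\ \text{ in }H_1(R_0),\qquad \mu_{j-1}=2\mu_j\ \text{ and }\ \ell_j=2\ell_{j-1}\ \text{ in }H_1(R_j).
\end{equation}
Thus $J_k$ has framing $4^k$. Being an iterated torus knot, it is invertible.

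Now let $\tau$ be the rotation of $S^3$ by $\pi$, and let $N\geq 2$ be even. Choose disjoint balls $B_1,\dots,B_N$ with $\tau B_i=B_{i^*}$. For $i\leq N/2$, choose in $B_i$ two disjoint co-oriented disks $\Delta_i^\pm$, with boundaries $\eta_i^\pm$. Choose also disjoint oriented unknots $\sx_i$ and $\sy_i$ in $B_i$, each meeting each disk once, such that:
\begin{itemize}
\item each of $\sx_i\cup\eta_i^+\cup\eta_i^-$ and $\sy_i\cup\eta_i^+\cup\eta_i^-$ is an unknot together with two meridians; and
\item $\sx_i\cdot\Delta_i^+=\sx_i\cdot\Delta_i^-=\sy_i\cdot\Delta_i^+=1$ and $\sy_i\cdot\Delta_i^-=-1$.
\end{itemize}
In the remaining balls put $\Delta_{i^*}^\pm=\tau\Delta_i^\pm$, $\sx_{i^*}=\tau\sy_i$ and $\sy_{i^*}=\tau\sx_i$. Let $E_0$ be the exterior of the $2N$-component unlink formed by the $\eta_i^\pm$.

Take $0$-framed parallel copies $\sx_i^1,\dots,\sx_i^{2N}$ of each $\sx_i$, and put $\sy_{i^*}^c=\tau\sx_i^c$. For $1\leq i,j\leq N$, join $\sx_i^j$ to $\sy_j^{N+i}$ by an arc in $E_0$. By general position, we may assume that these $N^2$ graphs and their $N^2$ images under $\tau$ are pairwise disjoint. Within a thin neighborhood of the $(i,j)$th graph, take the $0$-framed annuli around the two circles, drag one along the arc, and plumb it to the other. This gives a once-punctured torus $\Sigma_{ij}$. The $2N^2$ surfaces $\Sigma_{ij}$ and $\tau\Sigma_{ij}$ are disjoint. Let $\Gamma$ be the union of their boundaries, and let $E$ be the result of $(+1)$-surgery on each component of $\Gamma\subset E_0$.

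\begin{defn}
Let $Y_{N,k}$ be obtained from $E$ by gluing a copy of $M_k$ to the boundary torus at each $\eta_i^+$, and a copy of $-M_k$ to the torus at each $\eta_i^-$. We identify $\ell_k$ with the meridian of $\eta_i^\pm$ which crosses $\Delta_i^\pm$ positively, and $\mu_k$ with a longitude of $\eta_i^\pm$ lying in $\Delta_i^\pm$. The gluings are made equivariantly, so that $\tau$ extends to an involution of $Y_{N,k}$ permuting the copies of $\pm M_k$.
\end{defn}

\begin{lem}\label{lem:contractible}
The manifold $Y_{N,k}$ is equivariant $(+1)$-surgery on a boundary link in $(S^3,\tau)$ whose $2N^2$ components are exchanged in pairs. It bounds a contractible manifold.
\end{lem}

\begin{proof}
Gluing the copies of $\pm M_k$ to $E_0$ is a satellite operation. It turns each $B_i$ into a ball again, and so returns $S^3$ with its rotation. The strands through $\Delta_i^+$ are tied into $J_k$ with $4^k$ full twists, and those through $\Delta_i^-$ are tied into its mirror with $-4^k$ full twists. The surfaces lie in $E_0$, so $\Gamma$ is still a boundary link. This proves the first claim.

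In the new sphere, $\sx_i$ is the sum of $J_k$ and its mirror, with some orientations. It is slice because $J_k$ is invertible. Its framing becomes $4^k-4^k=0$. The $\sx_i$ lie in disjoint balls, so all of the curves $\sx_i^c$ bound disjoint disks in $B^4$ over which their framings extend. Up to a framed isotopy of the link $\bigcup\sx_i^c$, each of our surfaces contains exactly one component as a nonseparating curve, with the surface framing. Surgering the surfaces along the disks gives disjoint slice disks for $\Gamma$.

Remove neighborhoods of these slice disks from $B^4$ and attach a $(-1)$-framed $2$-handle along a meridian of each. The result is simply connected and acyclic, and its boundary is $(+1)$-surgery on $\Gamma$.
\end{proof}

\subsection{Small eigenvalues}\label{sec:5.2}

Fix $N$ and an equivariant homology sphere $Z$, and write $Y_k=Y_{N,k}\#Z$. We take the sum near the axis of $\tau$, away from all the balls and surfaces above. From now on, $C$ denotes a constant independent of $k$.

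We call $E\#Z$ and the copies of the $R_j$ the \textit{blocks} of $Y_k$. Fix metrics on $R_0$, on $R$, and ($\tau$-invariantly) on $E\#Z$. We require them to have the form $dt^2+d\theta^2+d\varphi^2$ on a collar of each boundary torus, where $\theta,\varphi\in\R/\Z$ are coordinates along $\mu_j$ and $\ell_j$. These glue to an invariant metric on $Y_k$. Enlarge each block by the adjoining collars of its neighbors. The enlarged blocks fall into finitely many isometry types, independent of $k$. They overlap in copies of $T^2\times I$, in the pattern of a tree.

By \eqref{eq:cable}, there is a closed $1$-form on $M_k$ with periods $2^{-j-k}$ on $\mu_j$ and $2^{j-k}$ on $\ell_j$. Assemble it from fixed closed forms on $R_0$ and $R$ which are constant combinations of $d\theta$ and $d\varphi$ on the collars. It is then pointwise bounded by $C2^{j-k}$ on $R_j$. Near $\partial M_k$ it equals $d\varphi+4^{-k}d\theta$. Cutting off the second term across this collar, we obtain a form $\omega_k$ which equals $d\varphi$ near $\partial M_k$ and satisfies
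\begin{equation}\label{eq:omega}
\|\omega_k\|_{L^3}\leq C,\qquad\|d\omega_k\|_{L^2}\leq C4^{-k},\qquad\int_{\pm M_k}\omega_k\wedge d\omega_k=\pm4^{-k}.
\end{equation}

The patching argument in the next proof is of a familiar kind \cite{Mc}. Chains of blocks with exponentially varying periods have also been used to control the spectrum on $1$-forms in \cite{Ru,AAGLZ}.

\begin{lem}\label{lem:spectrum}
There are $\lambda>0$ and $\kappa\geq1$ such that, for all large $k$, the manifold $Y_k$ satisfies \eqref{eq:sobolev} and has $\nu\leq N$.
\end{lem}

\begin{proof}
Unlabeled norms of forms are $L^2$-norms.

\smallskip\noindent\textit{Step 1: for some $\lambda>0$ independent of $k$, at most $2N$ eigenvalues of $D$ lie in $(-\lambda,\lambda)$.}
Let $a$ be a smooth coclosed real $1$-form. On each enlarged block $B$, Hodge theory gives a decomposition, linear in $a$,
\[
a|_B=h_B+d\phi_B+e_B,\qquad\|e_B\|\leq C\|da\|_{L^2(B)},
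\]
where $h_B$ lies in a fixed space of closed forms mapping isomorphically to $H^1(B;\R)$. Since $\Gamma$ is a boundary link in $E_0$, we have $b_1(E\#Z)=2N$. It thus suffices to show that $\|a\|\leq C\|da\|$ whenever $h_{E\#Z}=0$.

On an overlap $B\cap B'$, the form $h_B-h_{B'}$ is cohomologous to $e_{B'}-e_B$. Its periods are therefore at most $C\|da\|_{L^2(B\cup B')}$. In one copy of $\pm M_k$, let $p_j$ and $q_j$ be the periods of $h_{R_j}$ on $\mu_j$ and $\ell_j$; they determine $h_{R_j}$. By \eqref{eq:cable}, the equations
\[
q_k=0,\qquad q_{j-1}=\tfrac12q_j,\qquad p_0=q_0,\qquad p_j=\tfrac12p_{j-1}
\]
hold up to errors whose $\ell^2$-norm is at most $C\|da\|$. Hence
\[
\|q\|_{\ell^2}\leq\tfrac12\|q\|_{\ell^2}+C\|da\|,\qquad
\|p\|_{\ell^2}\leq\tfrac12\|p\|_{\ell^2}+\|q\|_{\ell^2}+C\|da\|.
\]
It follows that $\sum_B\|a-d\phi_B\|_{L^2(B)}^2\leq C\|da\|^2$.

Since the blocks form a tree, we may add constants to the $\phi_B$ so that $\phi_B-\phi_{B'}$ has mean zero on every overlap. The Poincar\'e inequality then bounds its norm there by $C\|d\phi_B-d\phi_{B'}\|_{L^2(B\cap B')}$. Patching the $\phi_B$ with fixed cutoff functions gives $\phi$ with $\|a-d\phi\|\leq C\|da\|$. Finally, $\|a\|\leq\|a-d\phi\|$ because $a$ is coclosed.

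\smallskip\noindent\textit{Step 2: for large $k$, at least $N$ of these eigenvalues are negative.}
There is a closed form on $E\#Z$ which equals $d\varphi$ near the torus at $\eta_i^-$ and vanishes near the other boundary tori. Indeed, a form dual to $\Delta_i^-$ has zero period on each component of $\Gamma$, so it can be chosen to vanish near $\Gamma$. Extend it by $\omega_k$ over the adjacent copy of $-M_k$, and by zero elsewhere, to obtain a form $\alpha_i$ on $Y_k$.

Let $\alpha=\sum c_i\alpha_i$ with $0\neq c\in\R^N$, and write $I(\alpha)=\int\alpha\wedge d\alpha$. By \eqref{eq:omega},
\[
I(\alpha)=-4^{-k}|c|^2\qquad\text{and}\qquad\|d\alpha\|^2\leq C16^{-k}|c|^2.
\]
Decompose the coclosed part of $\alpha$ as $\alpha'+\alpha''$, where $\alpha'$ is its component in the eigenspaces with eigenvalue in $(-\lambda,\lambda)$. Then $I(\alpha)=I(\alpha')+I(\alpha'')$ and $|I(\alpha'')|\leq\lambda^{-1}\|d\alpha\|^2$. For large $k$, we conclude that $I(\alpha')<0$ for all $c\neq0$. This proves the claim, and with Step 1 it gives $\nu\leq N$.

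\smallskip\noindent\textit{Step 3: the inequalities \eqref{eq:sobolev}.}
Let $b\in\cK$. Sum the interior elliptic estimates and Sobolev inequalities over the blocks, and use $\|b\|\leq\lambda^{-s}|b|_s$. This gives
\[
\|b\|_{L^6}+\|\nabla b\|_{L^2}\leq C|b|_1\qquad\text{and}\qquad\|\nabla b\|_{L^6}\leq C|b|_2.
\]
Thus the operators $D^{-z}$ and $\nabla D^{-1-z}$ on $\cK$ are uniformly bounded from $L^2$ to $L^2$ when $\operatorname{Re}z=0$, and from $L^2$ to $L^6$ when $\operatorname{Re}z=1$. By complex interpolation, they are uniformly bounded from $L^2$ to $L^3$ at $z=1/2$. These are the remaining inequalities.
\end{proof}

\subsection{Almost flat connections}\label{sec:5.3}

We use the action of $\tau$ on $\g^{2N}$ and the quartic $Q$ from Section~\ref{sec:3}.

\begin{lem}\label{lem:flat}
There is $\rho_0>0$ such that for every $k$ there is a smooth $G$-equivariant family of connections $\sigma(u)$ on $Y_k$, defined for $u\in\g^{2N}$ with $|u|\leq\rho_0$, which satisfies $\sigma(\tau u)=\tau^*\sigma(u)$ and
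\[
\|\sigma(u)\|_{L^3}\leq C|u|,\quad
\|F_{\sigma(u)}\|_{L^2}\leq C(|u|^3+4^{-k}),\quad
|cs(\sigma(u))-2Q(u)|\leq C(|u|^5+4^{-k}).
\]
\end{lem}

\begin{proof}
The disks and surfaces are permuted freely by $\tau$. We make each choice below for one member of each pair and transport it to the other, which ensures $\tau$-equivariance.

Let $\alpha_i^\pm$ be closed $1$-forms on $E_0$ dual to the $\Delta_i^\pm$, with disjoint supports in the balls $B_i$, and equal to $d\varphi$ near the corresponding boundary tori. Put $\epsilon_i=1$ for $i\leq N/2$ and $\epsilon_i=-1$ otherwise. Define
\[
u_i^+=\tfrac12(x_i+y_i),\qquad u_i^-=\tfrac12\epsilon_i(x_i-y_i),\qquad\sigma_0=\sum_i(u_i^+\alpha_i^++u_i^-\alpha_i^-).
\]
Note that $\tau$ exchanges $u_i^\pm$ and $u_{i^*}^\pm$. The connection $\sigma_0$ is flat, and $\Omega(\sigma_0)=0$ pointwise. Its periods on $\sx_i$ and $\sy_i$ are $x_i$ and $y_i$.

Let $\Sigma$ be one of the $2N^2$ surfaces, and let $U_\Sigma$ be a tubular neighborhood of $\partial\Sigma$. Use meridional and longitudinal coordinates $\theta,\varphi\in\R/\Z$ on it, adapted to the $0$-framing, so that $d\theta\wedge d\varphi$ orients $\partial U_\Sigma$. For small $u$, there is a unique small $v_\Sigma\in\g$ such that $v_\Sigma\,d\varphi$ and $\sigma_0$ have the same holonomy around $\partial\Sigma$ at a chosen basepoint. The loop $\partial\Sigma_{ij}$ is a commutator of loops homologous to $\pm\sx_i$ and $\pm\sy_j$. Hence
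\[
v_{\Sigma_{ij}}=\pm[x_i,y_j]+O(|u|^3),\qquad v_{\tau\Sigma_{ij}}=\pm[x_{j^*},y_{i^*}]+O(|u|^3),
\]
and so
\begin{equation}\label{eq:quartic}
\sum_\Sigma|v_\Sigma|^2=2Q(u)+O(|u|^5).
\end{equation}

On a slightly larger tubular neighborhood, there is a unique gauge transformation which equals $1$ at the basepoint and takes $\sigma_0$ to $v_\Sigma\,d\varphi$. It depends smoothly and $G$-equivariantly on $u$, and is the identity for $u=0$. Cutting off its logarithm, we obtain a flat connection $\sigma_1=O(|u|)$ on $E_0$ which equals $v_\Sigma\,d\varphi$ near each $U_\Sigma$. The gauge transformation is homotopic to the identity relative to $\partial E_0$, so $\int_{E_0}\Omega(\sigma_1)=0$. Since $\Omega(\sigma_1)$ vanishes on each $U_\Sigma$, its integral over $E_1=E_0-\bigcup\operatorname{int}U_\Sigma$ is also zero.

Let $\beta_\Sigma$ be a closed $1$-form on $E_1$ dual to $\Sigma$, supported near $\Sigma\cup U_\Sigma$ and equal to $d\theta$ near $\partial U_\Sigma$. These forms have disjoint supports. On $E_1$ put
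\[
\sigma=\sigma_1+b,\qquad b=-\sum_\Sigma v_\Sigma\beta_\Sigma.
\]
Then $db=0$ and $[b\wedge b]=0$, so $F_\sigma=[\sigma_1\wedge b]=O(|u|^3)$. In \eqref{eq:expand}, only the first and last terms on the right survive. Stokes' theorem gives
\begin{equation}\label{eq:csE}
\int_{E_1}\Omega(\sigma)=\sum_\Sigma\int_{\partial U_\Sigma}\la\sigma_1\wedge b\ra=\sum_\Sigma|v_\Sigma|^2.
\end{equation}

Near $\partial U_\Sigma$ we have $\sigma=v_\Sigma(d\varphi-d\theta)$. The form $d\varphi-d\theta$ has zero period on the $(+1)$-slope, so it extends to a closed form on the surgery solid torus. This extends $\sigma$ over $E$ with no further contribution to $F_\sigma$ or $\Omega(\sigma)$. Extend $\sigma$ by zero over the summand $Z$. Nothing so far depends on $k$.

Finally, extend $\sigma$ by $u_i^\pm\omega_k$ over the copy of $\pm M_k$ attached at $\eta_i^\pm$. The three estimates follow from \eqref{eq:omega}, \eqref{eq:quartic} and \eqref{eq:csE}.
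\end{proof}

\subsection{Proof of Theorem~\ref{thm:family}}

\begin{proof}[Proof of Theorem~\ref{thm:family}]
By Lemma~\ref{lem:contractible}, $Y_{N,k}$ bounds a contractible manifold. Given $Z$, take $\lambda$ and $\kappa$ from Lemma~\ref{lem:spectrum}, then $\delta$ from Theorem~\ref{thm:class}. Take $P$ from Proposition~\ref{prop:model}, and let $c>0$ be the minimum of $Q$ on $P$. None of these depends on $k$.

For the family of Lemma~\ref{lem:flat}, the function $f$ in Theorem~\ref{thm:class} satisfies
\[
f(u)\geq2Q(u)-C(|u|^5+4^{-k}).
\]
Choose $\rho\leq\rho_0$ so small that $C\rho\leq\delta$ and $C\rho^5\leq\min\{c\rho^4/2,\ \delta^2/16\}$. Then let $k$ be large enough that $4^{-k}\leq\rho^5$ and Lemma~\ref{lem:spectrum} applies. The conditions \eqref{eq:small} hold on the ball of radius $\rho$, and $f\geq c\rho^4>0$ on $\rho P$.

Let $X$ be an equivariant filling of $Y_{N,k}\#Z$. After rescaling the ball, Theorem~\ref{thm:class} gives a class to which Proposition~\ref{prop:model} applies. Thus
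\[
\nu+b^+(X)+\tor(X)\geq2N-1.
\]
Since $\nu\leq N$, the theorem follows.
\end{proof}

\subsection{Equivariant bounding and stabilization}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose even integers $N\geq n+1$ and $N'\geq n+2N^2+1$. Let $Y'=Y_{N',k'}$, with $k'$ large enough for Theorem~\ref{thm:family} to hold with $Z=S^3$. Then choose $k$ large enough for it to hold for $Y_{N,k}$ with $Z=-Y'$. The manifold
\[
Y=Y_{N,k}\,\#\,(-Y')
\]
bounds a contractible manifold $W$, obtained as a boundary connected sum. If $X$ is an equivariant filling of $Y$, then $b^+(X)+\tor(X)\geq N-1\geq n$.

By Lemma~\ref{lem:contractible}, attaching $(+1)$-framed $2$-handles along $\Gamma$ gives an equivariant cobordism $T$ from $-Y'$ to $Y$. It has $H_1(T;\Z)=0$ and $b^+(T)=2N^2$. Then $(-X)\cup_YT$ is an equivariant filling of $Y'$ with the same first homology as $X$. Hence
\[
b^-(X)+2N^2+\tor(X)\geq N'-1,
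\]
which gives $b^-(X)+\tor(X)\geq n$. In particular, $\tau$ does not extend over $W$, so $(W,\tau)$ is a cork.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:b2}]
We may assume that $X$ is connected. Since $\partial X$ is a homology sphere, the intersection form is nondegenerate and $H_2(X;\Z)\cong H^2(X;\Z)$. The torsion subgroups of $H_1$ and $H_2$ are therefore isomorphic, and
\[
\dim H_2(X;\Z_2)=b^+(X)+b^-(X)+2\tor(X).
\]
Now add the two inequalities of Theorem~\ref{thm:main}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:absolute}]
Let $(W,\tau)$ be as in Theorem~\ref{thm:main}, with boundary $Y$. Akbulut-Ruberman \cite[Lemma 2.3 and the Claim in Section 3]{AR} construct a homology cobordism $H$ from $Y$ to a $3$-manifold $\widehat Y$ such that:
\begin{enumerate}
\item $\pi_1(Y)\to\pi_1(H)$ is an isomorphism;
\item there is a cobordism $H'$ from $\widehat Y$ to $Y$ with $H\cup H'\cong Y\times I$ relative to the boundary; and
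\item every self-diffeomorphism of $\widehat Y$ extends to one of $H$ which is the identity on $Y$.
\end{enumerate}
Put $V_1=W\cup_{\mathrm{id}}H$ and $V_2=W\cup_\tau H$. These are contractible by (1). They are homeomorphic because $\tau$ extends to a homeomorphism of $W$ \cite{Fre}.

Suppose that $V_1\#M$ and $V_2\#M$ are diffeomorphic, where the sums are taken in the interior of $W$. By (3), we may assume that the diffeomorphism is the identity on $\widehat Y$. Attaching $H'$ and using (2), we obtain an extension of $\tau$ over $W\#M$. Theorem~\ref{thm:main} then gives $b^+(M)\geq n$ and $b^-(M)\geq n$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AAGLZ} A.~Abdurrahman, A.~Adve, V.~Giri, B.~Lowe and J.~Zung, \textit{Hyperbolic 3-manifolds with uniform spectral gap for coexact 1-forms}, preprint (2024).

\bibitem{Ak} S.~Akbulut, \textit{A fake compact contractible 4-manifold}, J. Differential Geom. \textbf{33} (1991).

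\bibitem{AR} S.~Akbulut and D.~Ruberman, \textit{Absolutely exotic compact 4-manifolds}, Comment. Math. Helv. \textbf{91} (2016). Numbering as in arXiv:1410.1461.

\bibitem{ADMT} A.~Alfieri, I.~Dai, A.~Mallick and M.~Taniguchi, \textit{Involutions and the Chern-Simons filtration in instanton Floer homology}, arXiv:2309.02309.

\bibitem{AP} C.~Allday and V.~Puppe, \textit{Cohomological methods in transformation groups}, Cambridge University Press, 1993.

\bibitem{DLM} A.~Daemi, X.~Liu and M.~Miller Eismeier, \textit{Instantons, indefinite 4-manifolds, and Dehn surgery}, arXiv:2608.27904.

\bibitem{DHM} I.~Dai, M.~Hedden and A.~Mallick, \textit{Corks, involutions, and Heegaard Floer homology}, arXiv:2002.02326.

\bibitem{DMT} I.~Dai, A.~Mallick and M.~Taniguchi, \textit{Exotic disks and singular instanton Floer homology}, arXiv:2606.05819.

\bibitem{DK} S.~K. Donaldson and P.~B. Kronheimer, \textit{The geometry of four-manifolds}, Oxford University Press, 1990.

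\bibitem{FS} R.~Fintushel and R.~J. Stern, \textit{Instanton homology of Seifert fibred homology three spheres}, Proc. London Math. Soc. \textbf{61} (1990).

\bibitem{Fre} M.~H. Freedman, \textit{The topology of four-dimensional manifolds}, J. Differential Geom. \textbf{17} (1982).

\bibitem{Fro} K.~A. Fr\o yshov, \textit{Mod 2 instanton homology and 4-manifolds with boundary}, preprint (2023).

\bibitem{Fu} M.~Furuta, \textit{Homology cobordism group of homology 3-spheres}, Invent. Math. \textbf{100} (1990).

\bibitem{Go} R.~E. Gompf, \textit{Stable diffeomorphism of compact 4-manifolds}, Topology Appl. \textbf{18} (1984).

\bibitem{Gu} G.~Guth, \textit{For exotic surfaces with boundary, one stabilization is not enough}, J. Eur. Math. Soc. \textbf{28} (2026).

\bibitem{Ka} S.~Kang, \textit{One stabilization is not enough for contractible 4-manifolds}, preprint (2022).

\bibitem{KPT} S.~Kang, J.~Park and M.~Taniguchi, \textit{Exotic diffeomorphisms on a contractible 4-manifold surviving two stabilizations}, preprint (2025).

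\bibitem{Kh} T.~Khandhawit, \textit{A new gauge slice for the relative Bauer-Furuta invariants}, Geom. Topol. \textbf{19} (2015). Numbering as in arXiv:1401.7590.

\bibitem{LRS} J.~Lin, D.~Ruberman and N.~Saveliev, \textit{On the Fr\o yshov invariant and monopole Lefschetz number}, J. Differential Geom. \textbf{123} (2023).

\bibitem{Li} M.~Lipyanskiy, \textit{Geometric cycles in Floer theory}, preprint (2014).

\bibitem{Ma} C.~Manolescu, \textit{Seiberg-Witten-Floer stable homotopy type of three-manifolds with $b_1=0$}, Geom. Topol. \textbf{7} (2003).

\bibitem{Mc} J.~McGowan, \textit{The $p$-spectrum of the Laplacian on compact hyperbolic three manifolds}, Math. Ann. \textbf{297} (1993).

\bibitem{Mu} T.~Mukohara, \textit{Strong corks derived from the Akbulut cork}, arXiv:2601.02230.

\bibitem{NST} Y.~Nozaki, K.~Sato and M.~Taniguchi, \textit{Filtered instanton Floer homology and the homology cobordism group}, arXiv:1905.04001.

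\bibitem{Ru} C.~G. Rudd, \textit{Stable isoperimetric ratios and the Hodge Laplacian of hyperbolic manifolds}, J. Topol. \textbf{16} (2023).

\bibitem{Wa} C.~T.~C. Wall, \textit{On simply-connected 4-manifolds}, J. London Math. Soc. \textbf{39} (1964).

\bibitem{We} K.~Wehrheim, \textit{Uhlenbeck compactness}, EMS Series of Lectures in Mathematics, 2004.

\end{thebibliography}

\end{document}
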